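# Property FD for $\mathbb Z^2\rtimes \mathrm{SL}_2(\mathbb Z)$, and a successor of $E_0$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\mathbb Z^2\rtimes\mathrm{SL}_2(\mathbb Z)$ has property FD, so its full C\*-algebra is residually finite-dimensional. This answers the question of Fournier-Facio and Willett whether a group with property (T) relative to an infinite subgroup can have either property. Following Korchagin, we localize representations over the spectrum of a commutative subalgebra. The main step is that every non-atomic singular quasi-invariant measure for $\mathrm{SL}_2(\mathbb Z)\curvearrowright\mathbb T^2$ is amenable. This also shows that the orbit relation of the action is a successor of $E_0$ under measure reducibility. The existence of such a successor was left open by Conley and Miller.

## 1. Introduction

Throughout, $\Gamma=\mathrm{SL}_2(\mathbb Z)$, $G=\mathbb Z^2\rtimes\Gamma$ and $\mathbb T^2=\mathbb R^2/\mathbb Z^2$. "Singular" means singular with respect to Lebesgue measure $\mathrm{Leb}$.

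### Finite-dimensional representations

A countable group has *property FD* if every unitary representation is weakly contained in the family of representations that factor through finite quotients. Its full C\*-algebra is then residually finite-dimensional (RFD).

Lubotzky and Shalom [LS] proved FD for free groups and surface groups. Shulman and Skalski [SS] treated semidirect products in which the acting group is amenable. Fournier-Facio and Willett [FW] established FD for finitely generated 3-manifold groups, limit groups, virtually free-by-cyclic groups and chordal right-angled Artin groups. Korchagin [Ko] proved that amalgamated free products of separable commutative C\*-algebras are RFD, and this was extended to other central amalgams in [CS, Sh1].

On the other hand, $C^*(\mathrm{SL}_3(\mathbb Z))$ is not RFD [Be]. Extending [LS, Question 6.5], Fournier-Facio and Willett ask whether an infinite property (T) group, "or just a group with property (T) relative to an infinite subgroup", can be FD or RFD [FW, Question 1.10]. The basic example of relative property (T) is the pair $(G,\mathbb Z^2)$. To our knowledge, the best previous result in this direction is Shulman's theorem that $C^*(G)$ is MF [Sh2], which provides only approximate finite-dimensional representations.

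**Theorem A.** *The group $\mathbb Z^2\rtimes\mathrm{SL}_2(\mathbb Z)$ has property FD. In particular its full C\*-algebra is RFD.*

This answers the relative form of the question. We do not settle the case of infinite property (T) groups. Since $C^*(G)$ fails the local lifting property [ISW, Corollary B], Theorem A also shows that FD does not imply the local lifting property.

### Quasi-invariant measures

Call a $\Gamma$-quasi-invariant probability measure $\mu$ on $\mathbb T^2$ *amenable* if there are Borel maps $\beta_n:\mathbb T^2\to\mathrm{Prob}(\Gamma)$ such that
$$\|\beta_n(\gamma x)-\gamma\beta_n(x)\|_1\to0\qquad\text{for all }\gamma\in\Gamma\text{ and }\mu\text{-a.e. }x.\tag{1.1}$$

**Theorem B.** *Every singular $\Gamma$-quasi-invariant probability measure $\mu$ on $\mathbb T^2$ with $\mu(\mathbb Q^2/\mathbb Z^2)=0$ is amenable.*

Invariant and stationary measures were classified in [BFLM, BQ]. Ozawa's solidity theorem [Oz], combined with [CI], gives hyperfiniteness for almost all singular components in the ergodic decomposition of Lebesgue measure under a subrelation. Theorem B assumes nothing about the origin of $\mu$, its dimension or its Radon–Nikodym derivatives.

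### Successors of $E_0$

A countable Borel equivalence relation $R$ is *measure reducible* to $R'$ if, for every Borel probability measure on its domain, the restriction of $R$ to some conull Borel set is Borel reducible to $R'$. Let $E_0$ be eventual equality on $2^{\mathbb N}$. A *successor of $E_0$* is a relation strictly above $E_0$ in this order, with no countable Borel equivalence relation strictly between the two.

Conley and Miller [CM] left open whether a successor exists, and showed that if one exists then uncountably many do. Grebík and Lutz [GL] proposed an approach through lossless expansion.

**Theorem C.** *The orbit relation $E$ of $\Gamma\curvearrowright\mathbb T^2$ is a successor of $E_0$ under measure reducibility. So is every Borel subequivalence relation of $E$ that is ergodic and non-hyperfinite with respect to $\mathrm{Leb}$.*

### Method

Korchagin cuts a representation of an amalgam along Borel subsets of the spectrum of the commutative amalgamated algebra. He then shrinks these sets to a point, where only a free product is left.

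For a free subgroup $F_2<\Gamma$ of finite index we have
$$C^*(\mathbb Z^2\rtimes F_2)=(C(\mathbb T^2)\rtimes\mathbb Z)*_{C(\mathbb T^2)}(C(\mathbb T^2)\rtimes\mathbb Z),$$
which is again an amalgam over a commutative algebra. That algebra is no longer central, so only invariant sets cut a representation. Over rational points, and over Lebesgue measure, freeness still finishes the argument. For the remaining part we shrink to a point, and what is left is the linear action on the tangent plane. We attach to almost every point a convex function on the space of Euclidean structures of that plane, and use it to prove amenability.

Several tools are borrowed. The derivative formulas for Gaussian entropy are known (see [PP]), and the covariance identity we use is familiar from stochastic localization [El]. Averaging entropy over scales is standard in fractal geometry [HS]. Section 6 uses the defect measures of Gérard and Tartar [Gé, Ta]. Passing from measures on $\mathbb T^2$ to measures on the projective line is classical in proofs of relative property (T), for example [Bu].

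## 2. Tame sets

Let $\mathbb D$ be the set of nonzero positive semidefinite real $2\times2$ matrices modulo positive scalars, with the action $\gamma\cdot S=\gamma S\gamma^T$. Normalizing the trace identifies $\mathbb D$ with a closed Euclidean disc. Its boundary is the projective line $\mathbb P^1$, via $v\mapsto vv^T$. Its interior $\mathbb H$ is the Klein model of the hyperbolic plane.

We represent points of $\mathbb H$ by matrices of determinant one. The geodesics are the curves
$$s\mapsto ge^{sA}g^T,\qquad g\in\mathrm{SL}_2(\mathbb R),\quad A\text{ symmetric and traceless}.$$
They are chords of the disc. We scale the metric so that this curve has speed $\|A\|$, the Hilbert–Schmidt norm.

Fix a quasi-invariant probability measure $\mu$. Call a Borel set $\Omega\subset\mathbb T^2$ *tame* if there is a Borel map $\sigma:\Omega\to\mathrm{Prob}(\mathbb D)$ such that, for every $\gamma\in\Gamma$,
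$$\sigma_{\gamma x}=\gamma_*\sigma_x\qquad\text{for $\mu$-a.e. }x\in\Omega\cap\gamma^{-1}\Omega .$$

**Lemma 2.1.**

1. *Countable unions of tame sets are tame.*
2. *If $\mathbb T^2$ is tame, then $\mu$ is amenable.*
3. *If $x\notin\mathbb Q^2/\mathbb Z^2$, then $\{x\}$ is tame.*

*Proof.* (1) After discarding an invariant null set, the formula $\sigma_{\gamma x}=\gamma_*\sigma_x$ extends $\sigma$ consistently to $\Gamma\Omega$. Countably many invariant tame sets can be made disjoint and their maps glued. Borel subsets of tame sets are tame.

(2) There are Borel maps $b_n:\mathbb D\to\mathrm{Prob}(\Gamma)$ with $\|b_n(\gamma z)-\gamma b_n(z)\|_1\to0$ for all $\gamma$ and $z$. On $\mathbb P^1$ this holds because a discrete subgroup of $\mathrm{SL}_2(\mathbb R)$ acts topologically amenably on the quotient by a closed amenable subgroup [BO, Theorem 5.4.1]. For $z\in\mathbb H$, take the uniform measure on the finitely many $\gamma$ that minimize $d(z,\gamma\cdot I)$. Now put $\beta_n(x)=\int b_n\,d\sigma_x$.

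(3) If $\gamma x=x$, then $\det(\gamma-I)=0$, since otherwise $x$ would be rational. So the stabilizer of $x$ consists of unipotent matrices, and therefore fixes a point of $\mathbb P^1$. ∎

The next lemma handles the zero-dimensional part of $\mu$. Put $U_\alpha(x)=\int d(x,y)^{-\alpha}\,d\mu(y)$.

**Lemma 2.2.** *If $\mu$ is non-atomic, then $\Omega_0=\{x:U_\alpha(x)=\infty\text{ for all }\alpha>0\}$ is tame.*

*Proof.* Let $\mu_x(B)=\mu(x+B)$ for $B\subset\{v\in\mathbb R^2:|v|<1/2\}$. For $\alpha,\delta>0$ put
$$\rho_x^{\alpha,\delta}=(|v|+\delta)^{-\alpha}\mu_x .$$
Let $\sigma_x^{\alpha,\delta}$ be the normalized image of this measure in $\mathbb P^1$. If $x\in\Omega_0$, the mass of $\rho_x^{\alpha,\delta}$ tends to infinity as $\delta\to0$, while its mass outside any fixed neighbourhood of $0$ stays bounded.

Fix $\gamma$ and let $f=d(\gamma^{-1}_*\mu)/d\mu$. By the Besicovitch differentiation theorem, almost every $x\in\Omega_0\cap\gamma^{-1}\Omega_0$ is a $\mu$-Lebesgue point of $f$ with $0<f(x)<\infty$. Fix such an $x$. Near $0$,
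$$\gamma^{-1}_*\rho_{\gamma x}^{\alpha,\delta}=f(x+v)\,w(v)\,\rho_x^{\alpha,\delta},\qquad w(v)=\Big(\frac{|v|+\delta}{|\gamma v|+\delta}\Big)^{\alpha}.$$
Here $\|\gamma\|_{\rm op}^{-\alpha}\le w\le\|\gamma\|_{\rm op}^{\alpha}$.

On a ball about $0$, the weight $(|v|+\delta)^{-\alpha}$ is a positive superposition of indicators of concentric balls. So the Lebesgue point property lets us replace $f(x+v)$ by $f(x)$, with an error that is negligible relative to the total mass as $\delta\to0$. Hence
$$\limsup_{\delta\to0}\|\sigma^{\alpha,\delta}_{\gamma x}-\gamma_*\sigma_x^{\alpha,\delta}\|\le\|\gamma\|_{\rm op}^{2\alpha}-1 .$$

By a diagonal choice of $\alpha_n,\delta_n\to0$, these differences tend to zero in $L^1(\Omega_0\cap\gamma^{-1}\Omega_0,\mu)$ for every $\gamma$. Any weak\* cluster point of $\sigma^{\alpha_n,\delta_n}$ in the dual of $L^1(\Omega_0,\mu;C(\mathbb P^1))$ is an equivariant family of probability measures. ∎

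## 3. Entropy averaged over scales is convex

Let $\mathcal N$ be the standard Gaussian measure on $\mathbb R^2$, with density $\varphi$. Let $\nu$ be a finite positive measure on $\mathbb T^2$, of mass $|\nu|$, and let $\Sigma$ be positive definite. Write $p$ for the density of $\nu*N(0,\Sigma)$ on $\mathbb T^2$, and put
$$H(\nu,\Sigma)=-\int p\log(p/|\nu|),\qquad H(0,\Sigma)=0.$$
This is smooth in $\Sigma$ and positively homogeneous in $\nu$. For $S\in\mathbb H$ and $T>0$ define
$$\Phi_T(\nu,S)=\frac1T\int_0^T\big(H(\nu,e^{-t}S)-H(\nu,e^{-t}I)\big)\,dt .$$

For the rest of this section $|\nu|=1$. Write $\Sigma=aa^T$. Take independent $X\sim\nu$ and $Z\sim\mathcal N$, and set $Y=X+aZ\in\mathbb T^2$. The conditional law $P_y$ of $Z$ given $Y=y$ is given by
$$\int F\,dP_y=\frac1{p(y)|\det a|}\int_{\mathbb R^2}(F\varphi)\big(a^{-1}(y-x)\big)\,d\tilde\nu(x),$$
where $\tilde\nu$ is the periodic lift of $\nu$. Thus $P_y$ is a blow-up of $\nu$ at $y$, seen through a Gaussian window.

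For a probability measure $P$ on $\mathbb R^2$ with all exponential moments, let $m(P)$ be its mean and $C(P)$ its covariance matrix. Let $C^\circ$ denote the traceless part of $C$. For $u\in\mathbb R^2$ define $\ell_u(P)$ and $\tau_uP$ by
$$\ell_u(P)=\int e^{-u\cdot z-|u|^2/2}dP(z),\qquad \int F\,d\tau_uP=\frac1{\ell_u(P)}\int F(z+u)e^{-u\cdot z-|u|^2/2}dP(z).$$
The formula for $P_y$ gives
$$p(y+au)=\ell_u(P_y)\,p(y),\qquad P_{y+au}=\tau_uP_y.\tag{3.1}$$

Put $K=-\nabla^2\log p$. Differentiating the logarithm of the first identity twice at $u=0$ gives
$$W:=a^TK(Y)a=I-C(P_Y).$$
Since $\mathbb E P_Y=\mathcal N$, the matrix $M:=\mathbb EW=\mathbb E\,[m(P_Y)m(P_Y)^T]$ satisfies $0\le M\le I$.

Let $J=\int pK=\int\nabla p\,\nabla p^T/p$. The derivatives with respect to $\Sigma$ in a symmetric direction $B$ are
$$dH(B)=\tfrac12\operatorname{tr}(BJ),\qquad dJ(B)=-\int p\,KBK.\tag{3.2}$$
To check these, it suffices to take $B=cc^T$, so that $dp(B)=\frac12\partial_c^2p$. The first formula is then integration by parts. For the second, write $b^TJb=\int\Psi(\partial_bp,p)$ with $\Psi(q,p)=q^2/p$. The Hessian of $\Psi$ evaluated on $(q',p')$ is $2(q'-qp'/p)^2/p$. Hence
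$$0=\int\partial_c^2\big[\Psi(\partial_bp,p)\big]=2\,b^TdJ(B)\,b+2\int p\,(b^TKc)^2 ,$$
which is the second formula.

Fix $g\in\mathrm{SL}_2(\mathbb R)$, and write $C_t,W_t,M_t$ for $C(P_Y),W,M$ when $a=e^{-t/2}g$. Since $M=a^TJa$, formula (3.2) gives
$$\frac d{dt}H(\nu,e^{-t}gg^T)=-1+\tfrac12\mathbb E\operatorname{tr}C_t,\tag{3.3}$$
$$M_t'=\mathbb E(W_t^2-W_t)=\mathbb E(C_t^2-C_t).\tag{3.4}$$

**Proposition 3.1.** *The function $\Phi_T(\nu,\cdot)$ is 1-Lipschitz on $\mathbb H$. For symmetric traceless $A$,*
$$\left|\frac{d^2}{ds^2}\Big|_{s=0}\Phi_T(\nu,ge^{sA}g^T)-\frac1{4T}\int_0^T\mathbb E\|[A,C_t]\|^2dt\right|\le\frac{\|A\|^2}{2T}.\tag{3.5}$$
*Consequently the Laplacian on $\mathbb H$ satisfies*
$$\left|\Delta\Phi_T(\nu,gg^T)-\frac1{2T}\int_0^T\mathbb E\|C_t^\circ\|^2dt\right|\le\frac1T.\tag{3.6}$$

*Proof.* By (3.2), the first derivative of $s\mapsto H(\nu,e^{-t}ge^{sA}g^T)$ at $0$ is $\frac12\operatorname{tr}(AM_t)$. Its absolute value is at most $\|A\|$. The second derivative is
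$$\tfrac12\operatorname{tr}(A^2M_t)-\tfrac12\mathbb E\operatorname{tr}(AW_tAW_t).$$
Substitute $M_t=\mathbb EW_t^2-M_t'$ from (3.4), and use the identity
$$\|[A,W]\|^2=2\operatorname{tr}(A^2W^2)-2\operatorname{tr}(AWAW).$$
The second derivative becomes
$$\tfrac14\mathbb E\|[A,C_t]\|^2-\tfrac12\operatorname{tr}(A^2M_t').$$
Integrating in $t$ and using $0\le M_t\le I$ proves (3.5).

If $A_1,A_2$ is an orthonormal basis of the symmetric traceless matrices, then $\sum_i\|[A_i,C]\|^2=2\|C^\circ\|^2$. Summing (3.5) over this basis gives (3.6). ∎

## 4. Localization to points

Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$, and put
$$h(\nu,S)=\lim_{T\to\omega}\Phi_T(\nu,S).$$
By Proposition 3.1 the convergence is locally uniform in $S$. The function $h(\nu,\cdot)$ is geodesically convex and $|\nu|$-Lipschitz, and it vanishes at $I$. Since $H(\gamma_*\nu,\gamma\Sigma\gamma^T)=H(\nu,\Sigma)$, we have
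$$h(\gamma_*\nu,\gamma\cdot S)-h(\gamma_*\nu,\gamma\cdot I)=h(\nu,S).\tag{4.1}$$

**Lemma 4.1.** $h(\nu_1+\nu_2,S)=h(\nu_1,S)+h(\nu_2,S)$.

*Proof.* We may assume $|\nu_1|+|\nu_2|=1$. Choose a pair $(i,X)$ with law $\delta_1\otimes\nu_1+\delta_2\otimes\nu_2$. Then
$$D(\Sigma)=H(\nu_1+\nu_2,\Sigma)-H(\nu_1,\Sigma)-H(\nu_2,\Sigma)$$
is the mutual information of $i$ and $Y$, so $0\le D\le\log2$. Adding independent noise cannot increase mutual information, so $D$ is nonincreasing for the usual order on positive matrices. Therefore $D(e^{-t}S)\to\sup D$ as $t\to\infty$, for every $S$. In particular $D(e^{-t}S)-D(e^{-t}I)\to0$. ∎

**Proposition 4.2.** *Let $\mu$ be quasi-invariant. There is a tame set $\Omega_1$ with the following property. Every non-null Borel set disjoint from $\Omega_1$ contains a non-null Borel set $\Omega$ such that $h(\mu|_\Omega,\cdot)$ is constant on a nonempty open subset of $\mathbb H$.*

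*Proof.* For fixed $S$, Lemma 4.1 shows that $f\mapsto h(f\mu,S)$ extends from $L^1(\mu)_+$ to a bounded linear functional. So there is a bounded Borel function $x\mapsto h_x(S)$ with
$$h(\nu,S)=\int h_x(S)\,d\nu(x)\qquad\text{for all }\nu\ll\mu.\tag{4.2}$$

Choose a countable dense $\Gamma$-invariant subset of $\mathbb H$ that contains $I$ and is closed under midpoints. For almost every $x$, the function $h_x$ is 1-Lipschitz and midpoint convex on this subset. It therefore extends to a continuous convex function on $\mathbb H$, and (4.2) remains true. By (4.1), for almost every $x$,
$$h_{\gamma x}(\gamma\cdot S)=h_x(S)+h_{\gamma x}(\gamma\cdot I)\qquad\text{for all }\gamma,S .$$

Taking closures in $\mathbb D$, define
$$\mathcal K_x=\bigcap_{c>\inf h_x}\overline{\{h_x<c\}} .$$
The infimum is allowed to be $-\infty$. The set $\mathcal K_x$ is a nonempty compact convex subset of the disc. It depends on $x$ in a Borel way, and $\mathcal K_{\gamma x}=\gamma\mathcal K_x$ almost everywhere.

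Let $\Omega_1$ be the set where $\mathcal K_x$ has empty interior. There $\mathcal K_x$ is a point or a segment. The uniform measure on its one or two extreme points shows that $\Omega_1$ is tame.

Every point of $\mathcal K_x\cap\mathbb H$ minimizes $h_x$. So for almost every $x\notin\Omega_1$, the function $h_x$ is constant on some member of a fixed countable base of $\mathbb H$. The conclusion follows from (4.2). ∎

## 5. The equality case

For $k\in L^1(\mathbb R^2)$ and a matrix or scalar $a$, let $k_a$ be the image of $k(z)\,dz$ under $z\mapsto az\bmod\mathbb Z^2$. Norms of measures are total variation norms.

Given $r_n\to0$, call a bounded sequence $(\theta_n)$ of positive measures on $\mathbb T^2$ *flat* if
$$\|\theta_n*k_{r_n}\|\to0\qquad\text{for all }k\in L^1(\mathbb R^2)\text{ with }\textstyle\int k=0 .$$
We record three elementary facts.

**(F1)** If $g_n\to g$ in $\mathrm{SL}_2(\mathbb R)$, flatness can equally be tested with $k_{r_ng_n}$. This is because $(g_n)_*k\to g_*k$ in $L^1$.

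**(F2)** If $(\theta_n)$ is flat and $\gamma\in\Gamma$, then $(\gamma_*\theta_n)$ is flat. This is because $\gamma_*(\theta*k_r)=\gamma_*\theta*(\gamma_*k)_r$.

**(F3)** If $(\theta_n)$ is flat, $\theta_n\le\nu$ for a fixed finite measure $\nu$, and $f\ge0$ is bounded and Borel, then $(f\theta_n)$ is flat. For continuous $f$, uniform continuity gives
$$\|(f\theta_n)*k_{r_n}-f\cdot(\theta_n*k_{r_n})\|\to0\qquad\text{for every }k\in L^1(\mathbb R^2).\tag{5.1}$$
The general case follows by approximation in $L^1(\nu)$.

**Proposition 5.1.** *Let $\nu$ be a probability measure with $\iint d(x,y)^{-\alpha}d\nu\,d\nu<\infty$ for some $\alpha\in(0,1]$. Suppose that $h(\nu,\cdot)$ is constant on a nonempty open set $O$. Then there are $r_n\to0$ and Borel sets $F_n\subset\mathbb T^2$ such that:*

- **(a)** $\liminf\nu(F_n)>0$;
- **(b)** *$(1_{F_n}\nu)$ is flat;*
- **(c)** *if $(\theta_n)$ is flat and $\theta_n\le\kappa\nu$ for a constant $\kappa$, then $\theta_n(\mathbb T^2\setminus F_n)\to0$.*

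*Proof.* **Step 1: three averages.** Take $0\le\psi\in C_c^\infty(O)$ with integral one. Along $\omega$,
$$\int\psi\,\Delta\Phi_T=\int\Phi_T\,\Delta\psi\to0 .$$
By (3.6) there are $T_n\to\infty$ and $S_n\in\operatorname{supp}\psi$ such that, with $C_t$ computed from $g_n=S_n^{1/2}$,
$$\frac1{T_n}\int_0^{T_n}\mathbb E\|C_t^\circ\|^2dt\to0.\tag{5.2}$$
We may assume that $g_n$ converges. By (3.4) and $0\le M_t\le I$,
$$\frac1{T_n}\int_0^{T_n}\mathbb E\operatorname{tr}(C_t-C_t^2)\,dt\to0.\tag{5.3}$$

Uniformly for $S\in\operatorname{supp}\psi$ and $T\ge0$, the density of $N(0,2e^{-T}S)$ at $v\in\mathbb T^2$ is $O(e^{(1-\alpha/2)T}d(v,0)^{-\alpha})$. So for $\Sigma=e^{-T}S$ the energy hypothesis gives $\int p^2=O(e^{(1-\alpha/2)T})$. By Jensen's inequality,
$$H(\nu,e^{-T}S)\ge-\log\int p^2\ge-(1-\alpha/2)T-O(1).$$
Also $H(\nu,S)\le0$. Integrating (3.3) therefore gives
$$\liminf_n\frac1{T_n}\int_0^{T_n}\mathbb E\operatorname{tr}C_t\,dt\ge\alpha.\tag{5.4}$$

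**Step 2: the limiting blow-ups.** Let $\mathcal P$ be the space of probability measures on $\mathbb R^2$ with all exponential moments. Give it the topology of convergence against continuous functions of at most exponential growth. It is Polish, and the sets
$$\Big\{P:\int e^{j|z|}dP\le c_j\text{ for all }j\in\mathbb N\Big\}$$
are compact. The maps $m$ and $C$ are continuous on $\mathcal P$. The maps $\ell_u(P)$ and $\tau_uP$ are jointly continuous in $(u,P)$.

Let $Q_{n,t}$ be the law of $P_Y$ for $a=e^{-t/2}g_n$, and let $Q_n$ be its average over $t\in[0,T_n]$. All these laws have barycentre $\mathcal N$. By Markov's inequality they form a tight family. By Jensen's inequality, every power of $\int e^{j|z|}dP$ is uniformly integrable for them.

Pass to a subsequence with $Q_n\to Q$. Then $Q$ has barycentre $\mathcal N$, and (5.2)–(5.4) give
$$\int\|C^\circ\|^2dQ=0,\qquad\int\operatorname{tr}(C-C^2)\,dQ=0,\qquad\int\operatorname{tr}C\,dQ\ge\alpha.\tag{5.5}$$

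By (3.1) and the translation invariance of Lebesgue measure, each $Q_{n,t}$ satisfies
$$\int\ell_u(P)\,\Theta(\tau_uP)\,dQ_{n,t}(P)=\int\Theta\,dQ_{n,t}\qquad(\Theta\in C_b(\mathcal P)).$$
Hence so does $Q$. Take $\Theta=\min(1,\|C^\circ\|)$. We find that for $Q$-a.e. $P$, the matrix $C(\tau_uP)$ is scalar for all rational $u$, and thus for all $u$.

This matrix is the Hessian of $\Lambda(u)=\log\int e^{-u\cdot z}dP(z)$. The equations $\Lambda_{12}=0$ and $\Lambda_{11}=\Lambda_{22}$ force all third derivatives of $\Lambda$ to vanish. So $P=N(m,cI)$ for some $m=m(P)$ and $c=c(P)\ge0$.

Since the barycentre of $Q$ is $\mathcal N$,
$$\int\cosh(u\cdot m)\,e^{(c-1)|u|^2/2}\,dQ=1\qquad\text{for all }u .$$
Let $u\to\infty$ along each coordinate axis. This shows that almost surely $c\le1$, and that $m=0$ where $c=1$. The second identity in (5.5) now gives $c\in\{0,1\}$. Thus $Q$ is concentrated on the closed set
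$$\mathcal Z=\{\delta_z:z\in\mathbb R^2\}\cup\{\mathcal N\},$$
and $Q(\{\mathcal N\})\ge\alpha/2$.

**Step 3: choice of scales and sets.** The set $\mathcal U=\{P:\operatorname{tr}C(P)>1\}$ is open, so $Q_n(\mathcal U)\ge\alpha/3$ for large $n$. Hence $Q_{n,t}(\mathcal U)\ge\alpha/6$ for a proportion at least $\alpha/6$ of the $t\in[0,T_n]$. Also $\int\min(1,\operatorname{dist}(P,\mathcal Z))\,dQ_n\to0$.

By Markov's inequality and tightness, after passing to a subsequence we can choose $t_n\to\infty$ such that $Q_{n,t_n}(\mathcal U)\ge\alpha/6$ and $Q_{n,t_n}$ converges to a law concentrated on $\mathcal Z$. Put
$$r_n=e^{-t_n/2},\qquad a_n=r_ng_n,\qquad Y_n=X+a_nZ .$$
Let $P_n$ be the conditional law of $Z$ given $Y_n$, and let $\eta_n=1_{\mathcal U}(P_n)$.

Define $\eta_n'$ in the same way, using the same $X$ and an independent copy $Z'$ of $Z$. By (3.1), $\eta_n'=1_{\mathcal U}(\tau_{Z'-Z}P_n)$. We have $\tau_u\mathcal N=\mathcal N$ and $\tau_u\delta_z=\delta_{z+u}$. So the function
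$$(P,u)\mapsto|1_{\mathcal U}(P)-1_{\mathcal U}(\tau_uP)|$$
vanishes on a neighbourhood of $\mathcal Z\times\mathbb R^2$. The pairs $(P_n,Z'-Z)$ are tight, and all their limit laws are concentrated on $\mathcal Z\times\mathbb R^2$. Therefore $\Pr(\eta_n\ne\eta_n')\to0$.

Put $w_n(x)=\mathbb E[\eta_n\mid X=x]$ and $F_n=\{w_n>1/2\}$. Then
$$\Pr\big(1_{F_n}(X)\ne\eta_n\big)=\int\min(w_n,1-w_n)\,d\nu\le2\int w_n(1-w_n)\,d\nu=\Pr(\eta_n\ne\eta_n')\to0.\tag{5.6}$$
Since $\mathbb E\eta_n\ge\alpha/6$, this proves (a).

**Step 4: proof of (b).** Let $k=\chi\varphi$, where $\chi\in C_c(\mathbb R^2)$ and $\int\chi\,d\mathcal N=0$. By (5.6),
$$\|(1_{F_n}\nu)*k_{a_n}\|=\mathbb E\,\Big|\mathbb E\big[1_{F_n}(X)\chi(Z)\mid Y_n\big]\Big|=\mathbb E\Big[\eta_n\Big|\int\chi\,dP_n\Big|\Big]+o(1).$$
This tends to zero, because $\mathcal N$ is the only point of $\mathcal Z$ in the closure of $\mathcal U$. Such functions $k$ are dense among the $L^1$ functions of integral zero. So (b) follows from (F1).

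**Step 5: proof of (c).** On $\mathcal Z$ the function $\operatorname{tr}C$ takes only the values $0$ and $2$. Hence
$$\mathbb E\big[(1-\eta_n)|Z-m(P_n)|^2\big]=\mathbb E\big[(1-\eta_n)\operatorname{tr}C(P_n)\big]\to0 .$$
Consider the measure $\mathbf P_n=\theta_n\otimes\mathcal N\le\kappa\,\nu\otimes\mathcal N$ for the pair $(X,Z)$. We keep $m(P_n)$ as the same function of $Y_n$ as before. By the last display and (5.6), for every $\varepsilon>0$,
$$\theta_n(\mathbb T^2\setminus F_n)\le\mathbf P_n\big(|Z-m(P_n)|\le\varepsilon\big)+o(1).$$

Partition $\mathbb R$ into $N$ intervals $L_1,\dots,L_N$ of Gaussian measure $1/N$. Take $\varepsilon$ smaller than each of their lengths. Let $V_{n,i}\subset\mathbb T^2$ be the set of values of $Y_n$ for which the first coordinate of $m(P_n)$ is within $\varepsilon$ of $L_i$. For each $n$, every point lies in at most three of the sets $V_{n,i}$.

Apply flatness of $(\theta_n)$ to the kernels $(1_{L_i}(z_1)-1/N)\varphi(z)$. This gives
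$$\begin{aligned}\mathbf P_n\big(|Z-m(P_n)|\le\varepsilon\big)&\le\sum_i\mathbf P_n(Z_1\in L_i,\ Y_n\in V_{n,i})\\&=\frac1N\sum_i\mathbf P_n(Y_n\in V_{n,i})+o(1)\le\frac{3\kappa}N+o(1).\end{aligned}$$
Since $N$ is arbitrary, (c) follows. ∎

## 6. Proof of Theorem B

Singularity is used only in the following proposition.

**Proposition 6.1.** *Let $\mu$ be singular and quasi-invariant, let $\mu(\Omega)>0$, and put $\nu=\mu|_\Omega/\mu(\Omega)$. Suppose that $r_n$ and $F_n$ satisfy (a)–(c) for $\nu$. Then $\Omega$ contains a non-null tame set.*

*Proof.* Put $\theta_n=1_{F_n}\nu$. For bounded Borel $f\ge0$, define a function in $L^2(\mathbb T^2,\mathrm{Leb})$ and a measure on $\mathbb P^1$ by
$$\xi_n(f)=\big((f\theta_n)*\varphi_{r_n}\big)^{1/2},\qquad\zeta_n(f)=\sum_{l\in\mathbb Z^2\setminus\{0\}}\big|\widehat{\xi_n(f)}(l)\big|^2\,\delta_{l^\perp}.$$
The inequality $|\sqrt b-\sqrt c|^2\le|b-c|$ gives
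$$\|\xi_n(f)-\xi_n(f')\|_2^2\le\|f-f'\|_{L^1(\nu)}.\tag{6.1}$$
Together with (5.1), it also gives $\|\xi_n(f)-\sqrt f\,\xi_n(1)\|_2\to0$ for continuous $f$.

The sequence $\xi_n(1)$ tends weakly to zero. Indeed, choose a compact Lebesgue-null set of $\nu$-measure greater than $1-\varepsilon$, and an open neighbourhood $V$ of it with $\mathrm{Leb}(V)<\varepsilon$. Cauchy–Schwarz on $V$ and on its complement gives $\int\xi_n(1)\le2\sqrt\varepsilon+o(1)$. So $\xi_n(1)$ tends to zero in $L^1$ and is bounded in $L^2$.

**The defect measure.** For $\chi\in C(\mathbb P^1)$, let $D_\chi$ be the Fourier multiplier with symbol $\chi(l^\perp)$, taken to be $0$ at $l=0$. For fixed $j\in\mathbb Z^2$,
$$\chi((l+j)^\perp)-\chi(l^\perp)\to0\qquad\text{as }l\to\infty .$$
So $D_\chi$ commutes modulo compact operators with multiplication by characters, and hence with $C(\mathbb T^2)$. We obtain a unital $*$-homomorphism from $C(\mathbb T^2\times\mathbb P^1)$ to the Calkin algebra.

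The positive functional $\lim_\omega\langle\,\cdot\,\xi_n(1),\xi_n(1)\rangle$ vanishes on compact operators, so it defines a measure on $\mathbb T^2\times\mathbb P^1$. The first marginal of this measure is $\lim_\omega\theta_n\le\nu$, which is nonzero by (a).

Disintegrating, we get a Borel family of measures $\sigma_x$ on $\mathbb P^1$, of mass at most one and not $\nu$-a.e. zero, such that
$$\lim_{n\to\omega}\zeta_n(f)=\int f(x)\,\sigma_x\,d\nu(x)\qquad\text{weakly}.\tag{6.2}$$
This holds for continuous $f\ge0$ by construction. By (6.1) it then holds for all bounded Borel $f\ge0$.

**Equivariance.** Fix $\gamma\in\Gamma$. Let $B\subset\Omega\cap\gamma^{-1}\Omega$ be a Borel set such that $\gamma_*(1_B\nu)=f\nu$ with $f$ bounded. Countably many such sets cover $\Omega\cap\gamma^{-1}\Omega$ up to a null set, and their Borel subsets have the same property.

By (b), (F2) and (F3), both sequences
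$$\gamma_*(1_B\theta_n)\le\|f\|_\infty\,\nu\qquad\text{and}\qquad\gamma^{-1}_*(f\theta_n)=1_{B\cap\gamma^{-1}F_n}\,\nu$$
are flat. Applying (c) to each gives $\nu\big(B\cap(F_n\,\triangle\,\gamma^{-1}F_n)\big)\to0$. Equivalently,
$$\|\gamma_*(1_B\theta_n)-f\theta_n\|\to0 .$$

We have $\xi_n(1_B)^2\circ\gamma^{-1}=\gamma_*(1_B\theta_n)*(\gamma_*\varphi)_{r_n}$. Flatness, applied to the kernel $\gamma_*\varphi-\varphi$, now yields
$$\|\xi_n(1_B)\circ\gamma^{-1}-\xi_n(f)\|_2\to0 .$$
Composition with $\gamma^{-1}$ moves the Fourier coefficient at $l$ to $\gamma^{-T}l$, and $(\gamma^{-T}l)^\perp=\gamma(l^\perp)$. Hence $\|\gamma_*\zeta_n(1_B)-\zeta_n(f)\|\to0$. By (6.2),
$$\int_B\gamma_*\sigma_x\,d\nu(x)=\int f(y)\,\sigma_y\,d\nu(y)=\int_B\sigma_{\gamma x}\,d\nu(x).$$
Since $B$ is arbitrary, $\sigma_{\gamma x}=\gamma_*\sigma_x$ almost everywhere on $\Omega\cap\gamma^{-1}\Omega$. After normalizing $\sigma_x$, we see that the non-null set $\{x\in\Omega:\sigma_x\ne0\}$ is tame. ∎

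*Proof of Theorem B.* The atoms of $\mu$ form a countable invariant set, which is tame by Lemma 2.1. So it suffices to show that $\mathbb T^2$ is tame when $\mu$ is non-atomic.

By Lemma 2.1(1) there is a tame set of maximal measure. We may take it to contain the sets $\Omega_0$ and $\Omega_1$ of Lemma 2.2 and Proposition 4.2. Suppose that its complement is not null.

The complement then contains a non-null set on which $U_\alpha$ is bounded, for some $\alpha\in(0,1]$. By Proposition 4.2, that set contains a non-null $\Omega$ such that $\nu=\mu|_\Omega/\mu(\Omega)$ satisfies both hypotheses of Proposition 5.1. By Proposition 6.1, $\Omega$ contains a non-null tame set. This contradicts maximality.

So $\mathbb T^2$ is tame, and Lemma 2.1(2) finishes the proof. ∎

## 7. Proof of Theorem A

We use two results of [LS]: free groups have FD, and a group with a finite-index FD subgroup has FD. Consequently each virtually free group $G/q\mathbb Z^2=(\mathbb Z/q)^2\rtimes\Gamma$ has FD.

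Let $\mathcal C$ be the class of representations of $G$ that are trivial on $q\mathbb Z^2$ for some $q\ge1$. It suffices to show that every representation $\pi$ of $G$ on a separable Hilbert space is weakly contained in $\mathcal C$. We write $\prec$ for weak containment.

Identify $C^*(\mathbb Z^2)$ with $C(\mathbb T^2)$ by sending $v$ to $e_v(x)=e^{2\pi i\det(v,x)}$. As in [Ko], extend $\pi$ to bounded Borel functions on $\mathbb T^2$. Then
$$\pi(\gamma)\pi(f)\pi(\gamma)^*=\pi(f\circ\gamma^{-1}).$$
So the spectral measure class of $\pi|_{\mathbb Z^2}$ is quasi-invariant, and every invariant Borel set gives an invariant subspace. The $\Gamma$-saturation of a Lebesgue-null set is Lebesgue-null. Hence $\pi$ is a direct sum of representations of the following three types.

**Case 1: the spectral measure is concentrated on $\mathbb Q^2/\mathbb Z^2$.** Decompose $\pi$ according to the order $q$ of the point. The summand for $q$ is trivial on $q\mathbb Z^2$, so it belongs to $\mathcal C$.

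**Case 2: the spectral measure is absolutely continuous.** Let $F<\Gamma$ be a free subgroup of finite index, and put $G_0=\mathbb Z^2\rtimes F$. We have $\pi\subset\operatorname{Ind}_{G_0}^G(\pi|_{G_0})$. Induction preserves weak containment and triviality on $q\mathbb Z^2$. So it suffices to approximate $\pi|_{G_0}$ by representations of $G_0$ that are trivial on some $q\mathbb Z^2$.

Add to $\pi$ countably many copies of the natural representation on $L^2(\mathbb T^2)$. By spectral multiplicity theory we may then take the Hilbert space to be $L^2(\mathbb T^2;\ell^2)$, with
$$(\pi(v)\xi)(x)=e_v(x)\xi(x),\qquad(\pi(s)\xi)(x)=u_s(x)\,\xi(s^{-1}x).\tag{7.1}$$
Here $s$ runs over a free basis of $F$, and the maps $u_s:\mathbb T^2\to U(\ell^2)$ are measurable.

Since $F$ is free, *every* choice of measurable maps $u_s$ defines a representation of $G_0$ by (7.1). The group $U(\ell^2)$ is separable and metrizable in the strong topology. So each $u_s$ is a limit in measure of maps that are constant on the squares of a dyadic grid, and the corresponding representations converge strongly to $\pi|_{G_0}$. We may therefore assume that the $u_s$ are such step functions, defined everywhere.

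The finite set $\mathbb T^2[q]=q^{-1}\mathbb Z^2/\mathbb Z^2$ is invariant. Give it the uniform probability measure. Then (7.1) also defines a representation $\pi_q$ on $L^2(\mathbb T^2[q];\ell^2)$, and $\pi_q$ is trivial on $q\mathbb Z^2$.

Let $\xi$ be a dyadic step function and let $g\in G_0$. The function $x\mapsto\langle(\pi(g)\xi)(x),\xi(x)\rangle$, computed pointwise from (7.1), is bounded and continuous off finitely many line segments. Its averages over $\mathbb T^2[q]$ are Riemann sums. Thus
$$\big\langle\pi_q(g)\,\xi|_{\mathbb T^2[q]},\ \xi|_{\mathbb T^2[q]}\big\rangle\to\langle\pi(g)\xi,\xi\rangle .$$
Step functions are dense, so $\pi|_{G_0}\prec\bigoplus_q\pi_q$.

**Case 3: the spectral measure is singular and vanishes on $\mathbb Q^2/\mathbb Z^2$.** Theorem B gives maps $\beta_n$ satisfying (1.1). Define isometries
$$V_n\xi=\sum_{t\in\Gamma}\pi\big(\beta_n(\cdot)(t)^{1/2}\big)\xi\otimes\delta_t$$
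into the space of $\pi\otimes\lambda_{G/\mathbb Z^2}$. They intertwine the actions of $\mathbb Z^2$. If $\mu_\xi$ is the spectral measure of $\xi$ and $\gamma\in\Gamma$, then
$$\|V_n\pi(\gamma)\xi-(\pi\otimes\lambda_{G/\mathbb Z^2})(\gamma)V_n\xi\|^2\le\int\|\beta_n(\gamma x)-\gamma\beta_n(x)\|_1\,d\mu_\xi(x)\to0 .$$
Since $\mathbb Z^2$ is amenable, we get
$$\pi\prec\pi\otimes\lambda_{G/\mathbb Z^2}\cong\operatorname{Ind}_{\mathbb Z^2}^G(\pi|_{\mathbb Z^2})\prec\lambda_G .$$
The regular representation $\lambda_G$ falls under Case 2. This proves Theorem A. ∎

FD passes to subgroups and to finite-index overgroups. So $\mathbb Z^2\rtimes\Gamma'$ has FD for every subgroup $\Gamma'\le\mathrm{GL}_2(\mathbb Z)$.

## 8. Proof of Theorem C

We use the following standard facts.

- An amenable nonsingular countable equivalence relation is hyperfinite on a conull set [CFW].
- A countable Borel equivalence relation is hyperfinite if and only if it is Borel reducible to $E_0$ [DJK].
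- $E_0$ Borel reduces to every non-smooth Borel equivalence relation [HKL].
- By the Lusin–Novikov theorem, countable-to-one Borel maps have Borel images and Borel right inverses.

**Lemma 8.1.** *For every singular probability measure $\mu$ on $\mathbb T^2$, the relation $E$ is hyperfinite on a $\mu$-conull Borel set.*

*Proof.* Enumerate $\Gamma$ as $(\gamma_i)_{i\ge1}$ and replace $\mu$ by $\sum_i2^{-i}(\gamma_i)_*\mu$. This measure is singular and quasi-invariant, and it dominates the original measure class. Rational orbits are finite, so we may discard them.

Take $\beta_n$ from Theorem B and put $\lambda_n^x=\sum_t\beta_n(x)(t)\,\delta_{t^{-1}x}$. This is a probability measure on the orbit of $x$, and $\|\lambda_n^{\gamma x}-\lambda_n^x\|_1\to0$ almost everywhere. So $E$ is amenable for $\mu$, and [CFW] applies. ∎

Let $R\subset E$ be ergodic and non-hyperfinite for $\mathrm{Leb}$. The relation $E$ itself qualifies, since it comes from an essentially free, ergodic, measure-preserving action of a nonamenable group. Then $R$ is strictly above $E_0$.

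Suppose that a countable Borel equivalence relation $R'$ is measure reducible to $R$ but not to $E_0$. We must show that $R$ is measure reducible to $R'$.

Choose a probability measure $\eta$ such that $R'$ is not Borel reducible to $E_0$ on any $\eta$-conull set. Choose a Borel reduction $\rho$ of $R'$ to $R$, defined on an $\eta$-conull Borel set. Let $B$ be the $R$-saturation of the image of $\rho$. By Lusin–Novikov, $B$ is Borel and $R|_B$ is Borel reducible to $R'$.

If $\mathrm{Leb}(B)=0$, then $\rho_*\eta$ is singular. By Lemma 8.1, $R$ is then hyperfinite on a $\rho_*\eta$-conull set, which contradicts the choice of $\eta$. So $\mathrm{Leb}(B)=1$ by ergodicity. It remains to show that $R$ is measure reducible to $R|_B$.

Let $\mu$ be any probability measure on $\mathbb T^2$. The relation $R|_B$ is not smooth. The product of $E_0$ with equality on $2^{\mathbb N}$ is hyperfinite, so it Borel reduces to $R|_B$. Hence $B$ contains uncountably many pairwise disjoint $R$-invariant Borel sets, each receiving a reduction of $E_0$. One of them, say $N$, is $\mu$-null.

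The complement of $B$ is Lebesgue-null. By Lemma 8.1, after removing a $\mu$-null set, the restriction of $R$ to this complement reduces to $E_0$, and hence to $R|_N$. Combine this reduction with the identity map on $B\setminus N$. The result is a Borel reduction of $R$ to $R|_B$ on a $\mu$-conull set. ∎
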